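\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\Kl}{K^{\log}}
\newcommand{\pos}[1]{\langle #1^{\,n}\rangle}
\DeclareMathOperator{\vol}{vol}
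\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[CM Stability of Non-Uniruled Manifolds]{CM Stability and K-Stability of Non-Uniruled Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Paul and Tian identified the weight of the refined CM polarization along a one parameter subgroup with the generalized Futaki invariant, and deduced that CM stability implies K-stability. We prove the converse for every polarized manifold which is not uniruled, in any dimension and with no uniformity assumption. It follows from a rigidity theorem. If such a manifold is K-semistable, then every arc of CM weight zero defines the same normalized degeneration as a one parameter subgroup. On an arbitrary K-semistable manifold, any other arc of weight zero has a limit on which the additive group acts, moving every component.
\end{abstract}
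\maketitle

\section{Introduction}

\subsection{Statement of Results}
We work over $\C$ and fix the following data.
\begin{enumerate}
\item $X$ is a connected projective manifold of dimension $n\geq1$.
\item $L$ is an ample line bundle on $X$, and $\mu=-nK_X\cdot L^{n-1}/L^n$.
\item When $L$ is very ample, $X\subset\PP^N$ is embedded by $|L|$, $z$ is its point in the Hilbert scheme, and $G=SL(N+1,\C)$.
\end{enumerate}
Let $\mathcal M_i$ be the Knudsen--Mumford coefficients of the universal family. The refined CM polarization of Paul and Tian \cite{PT} is the $G$-linearized line bundle
\[
\mathbb L_1=\mathcal M_{n+1}^{\,n(n+1)+\mu}\otimes\mathcal M_n^{-2(n+1)}
\]
on the Hilbert scheme. An \emph{arc} is an element $\gamma\in G(\C((t)))$. The path $\gamma(t)z$ extends over $t=0$ and gives a flat degeneration of $X$. Its normalization is the \emph{model of $\gamma$} (see section \ref{s:models}).

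\begin{definition}[The weight of an arc]
Let $e$ be a nonzero vector in the fiber of $\mathbb L_1^\vee$ at $z$. The weight $w(\gamma)$ is the order of the pole of $\gamma(t)e$ at $t=0$.
\end{definition}

The main theorem of \cite{PT} says that for a one parameter subgroup $\lambda$, the weight $w(\lambda)$ is the generalized Futaki invariant of \cite{D1}, up to a normalizing constant. Our sign is opposite to that of \cite{PT}. Thus $(X,L)$ is \emph{K-semistable} if $w(\lambda)\geq0$ for all $\lambda$ and all very ample powers of $L$. It is \emph{K-stable} if moreover $w(\lambda)=0$ only when the model of $\lambda$ is trivial \cite{LX}.

The bundle $\mathbb L_1$ is not ample \cite{FR}, so the Hilbert--Mumford theorem does not reduce arcs to one parameter subgroups. Our first theorem provides this reduction.

\begin{theorem}[The numerical criterion for the refined CM polarization]\label{t:arcs}
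Let $(X,L)$ be K-semistable with $L$ very ample, and let $\gamma$ be an arc.

\noindent i) $w(\gamma)\geq0$.

\noindent ii) Assume that $X$ is not uniruled and that $w(\gamma)=0$. Then the model of $\gamma$ is the model of a one parameter subgroup of $GL(N+1,\C)$ whose generalized Futaki invariant is zero.
\end{theorem}

Regard the K-energy $\nu$ and Aubin's functional $J$ as functions on $G$, by pulling back the Fubini--Study metric. Following Tian \cite{T1,T2}, we call $X$ \emph{CM stable} with respect to $L$ if $\nu$ is bounded below on $G$ and $\nu(\sigma_i)\to\infty$ whenever $J(\sigma_i)\to\infty$.

\begin{corollary}\label{c:main}
Assume that $X$ is not uniruled.

\noindent i) Let $(X,L)$ be K-semistable with $L$ very ample. Then $X$ is CM stable with respect to $L$ if and only if $\nu\to\infty$ along every one parameter subgroup of $G$ along which $J\to\infty$. In this case $\nu\geq\epsilon J-C$ on $G$ for some $\epsilon,C>0$.

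\noindent ii) $(X,L)$ is K-stable if and only if $X$ is CM stable with respect to every very ample power of $L$.
\end{corollary}

In particular the corollary applies to every polarization of every manifold of nonnegative Kodaira dimension.

Both statements come from a theorem about the invariant $M(\cX,\cL)$ of a model. It is defined in \eqref{e:M}, and up to a positive factor it is the slope of the K-energy.

\begin{theorem}[Rigidity of models of weight zero]\label{t:models}
Let $(X,L)$ be K-semistable and let $(\cX,\cL)$ be an ample model.

\noindent i) $M(\cX,\cL)\geq0$.

\noindent ii) Suppose that $M(\cX,\cL)=0$ and that $(\cX,\cL)$ is not a test configuration. Then, after a normalized base change, the central fiber is reduced and has a $\Ga$-action which is nontrivial on every irreducible component.

\noindent iii) Suppose that $M(\cX,\cL)=0$ and that $X$ is not uniruled. Then $(\cX,\cL)$ is a test configuration, and the proper transform of $X\times\{0\}$ is a component of its central fiber.
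\end{theorem}

\begin{remark}
The rigidity statements fail without a hypothesis on $X$. If $\Ga$ acts on $(X,L)$ with generator $\xi\neq0$, as it does on $\PP^n$, then $\exp(\xi/t)$ has weight zero and its model is not a test configuration. We do not determine for which uniruled manifolds Corollary \ref{c:main} remains true. Theorem \ref{t:models} ii) describes the only way in which it can fail.
\end{remark}

\subsection{Background from Geometric Analysis}
Tian introduced CM stability and K-stability in connection with K\"ahler--Einstein metrics \cite{T1}, and proposed that they are equivalent \cite{T2}. Paul \cite{P} expressed $\nu$ on $G$ through a pair of vectors in two representations. One parameter subgroups do not suffice to test the stability of a general pair; see \cite{DR} and the erratum to \cite{BHJ2}. Arcs do suffice. They were brought into the subject by Donaldson \cite{D2} and Wang \cite{W}. Dervan and Reboulet \cite{DR} proved that coercivity of $\nu$ on $G$ is equivalent to uniform K-stability with respect to arcs.

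The remaining problem is to pass from test configurations to arcs. Under the stronger hypothesis of \emph{uniform} K-stability this is now possible through canonical metrics. Following work of Li \cite{L1,L2}, Boucksom and Jonsson \cite{BJ}, and Darvas and Zhang \cite{DZ1}, Trusiani \cite{Tr} proved that uniform K-stability gives a metric of constant scalar curvature. The K-energy is then coercive \cite{BDL}. These methods also yield part i) of Theorems \ref{t:arcs} and \ref{t:models}, for which we claim no novelty. We prove it because it is a special case of the inequality we need anyway.

These methods replace an arc by a limit of test configurations. Strict inequalities are lost in the limit, so they do not exclude arcs of weight zero. The new content of this paper is the case of equality. To our knowledge the converse in Corollary \ref{c:main} was previously available only for classes of manifolds, such as anticanonically polarized ones, in which K-stability is known to imply uniform K-stability.

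\subsection{Outline of the Argument}
Suppose that a model of weight zero is not a test configuration. Then the vector field $t\partial_t$ has a pole, and its leading term generates a $\Ga$-action on the central fiber. When $K_X$ is pseudoeffective, we show that $X$ itself survives as a component of that fiber. The action is trivial on this component. Hence there is a component $Y$ which is moved, and which has a pointwise fixed double divisor. We show that such a $Y$ is unstable, and that its instability can be lifted to $X$.

The destabilizing filtration need not be finitely generated, and we have little control of the singularities of $Y$. For these reasons we work with volumes and deform the polarization in the direction of the canonical class. Such deformations are central in \cite{L2,DZ1}; see also \cite{DZ2}. The filtration attached to a model appears in \cite{Sz,BX}, and the two parameter family in Lemma \ref{l:ext} is the one used to define S-completeness in \cite{AHH}.

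\section{The Refined CM Polarization along Arcs}

\subsection{Models and Weights}\label{s:models}
A \emph{model} of $(X,L)$ is a normal projective variety $\cX\to\PP^1$ with a $\Q$-line bundle $\cL$, identified with $(X,L)\times(\PP^1\setminus0)$ away from the central fiber $\cX_0$. We call it
\begin{itemize}
\item \emph{ample} if $\cL$ is relatively ample;
\item a \emph{test configuration} if the $\C^*$-action on $\PP^1\setminus 0$ extends to $\cX$;
\item \emph{trivial} if $\cX=X\times\PP^1$;
\item \emph{snc} if it is smooth, dominates $X\times\PP^1$, and $\cX_0$ has simple normal crossing support.
\end{itemize}
We omit pullbacks from the notation. We write $\cL\geq\cL'$ if the difference, a divisor supported over $0$ on a common model, is effective. We call $\cL$ \emph{positive} if $\cL\geq L+\cX_0$. A positive $\cL$ is big, and it is nef if it is relatively nef.

Put $\Kl_\cX=K_{\cX/\PP^1}+\cX_{0,\mathrm{red}}-\cX_0$. For relatively semiample $\cL$ let
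\begin{equation}\label{e:M}
M(\cX,\cL)=\Kl_\cX\cdot\cL^n+\frac{\mu}{n+1}\cL^{n+1}.
\end{equation}
This number is unchanged by pullback to a higher model and by adding fibers to $\cL$. By the ramification formula it is multiplied by $d$ under the normalized base change $t\mapsto t^d$, and for divisible $d$ the new central fiber is reduced. K-semistability means that $M\geq0$ on ample test configurations. K-stability means that $M>0$ on the nontrivial ones \cite{BHJ1}.

An arc $\gamma$ determines a lattice in $H^0(X,L)((t))$, spanned by the coordinates composed with $\gamma(t)$. Glue this lattice to the trivial bundle over $\PP^1\setminus0$. Let $\cX_\gamma$ be the closure of $X\times(\PP^1\setminus0)$ in the resulting projective bundle. The model $(\cX,\cL)$ of $\gamma$ is the normalization of $(\cX_\gamma,\cO(1))$, and $w(\gamma)$ is the degree of $\mathbb L_1$ for the family $\cX_\gamma$. The two leading terms of Riemann--Roch on $\cX$ give, as in \cite{W,BHJ1},
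\begin{equation}\label{e:w}
\frac{w(\gamma)}{n+1}=M(\cX,\cL)+(\cX_0-\cX_{0,\mathrm{red}})\cdot\cL^n+2q(\gamma).
\end{equation}
Here $q(\gamma)\geq0$ is the degree of the $n$-dimensional cycle of the sheaf $\cO_\cX/\cO_{\cX_\gamma}$.

\subsection{Big Models}
Let $\cL$ be a big class on a projective manifold of dimension $n+1$. We use the following results of \cite{BFJ} on the positive intersection product $\pos{\cL}$.
\begin{itemize}
\item The volume is $C^1$ on the big cone. Its derivative in the direction $D$ is $(n+1)D\cdot\pos{\cL}$.
\item For a prime divisor $D$, the number $D\cdot\pos{\cL}$ is the restricted volume of $\cL$ along $D$.
\item If $m\cN_m$ is the moving part of $|m\cL|$ on a resolution, then $\cN_m^{n+1}\to\vol(\cL)$ and $D\cdot\cN_m^n\to D\cdot\pos{\cL}$.
\end{itemize}
For test configurations the next proposition is due to Trusiani \cite{Tr}, in answer to a conjecture of Li \cite{L2}. We need it for all models, so we give a proof.

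\begin{proposition}\label{p:big}
Assume that $M\geq0$ on all ample models. Then every snc model $\cZ$ with a positive $\cL$ satisfies
\[
\Kl_\cZ\cdot\pos{\cL}+\frac{\mu}{n+1}\vol(\cL)\geq0.
\]
The same holds with test configurations in place of models in both the hypothesis and the conclusion.
\end{proposition}

\begin{proof}
Choose $c>0$ such that $\Theta=cL-K_X$ is ample on $X$. Let $m\cN$ be the moving part of $|m\cL|$ on an snc model $\cZ'$ over $\cZ$. Then $\cN$ is positive and semiample. For rational $\tau>0$ put
\[
\cN_\tau=\cN+\tau(\Kl_{\cZ'}+\Theta).
\]
This extends $(1+c\tau)L$. Since $\Kl_{\cZ'}\geq K_X$, we have $\cN_\tau\geq\cN+c\tau L$.

Over $\PP^1$, the class $\cN_\tau/\tau$ is $\Q$-linearly equivalent to a klt log canonical divisor. Indeed, we may subtract a small multiple of the fiber from $\cZ'_{0,\mathrm{red}}$ and add a general $\Q$-divisor in the semiample class $\Theta+\cN/\tau$. By \cite[Theorem 1.2]{BCHM}, a relatively big klt log canonical divisor has a relative ample model. So $\cN_\tau$ has one, say $(\cX_\tau,\cL_\tau)$.

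The class $\cL_\tau$ is nef, and $\cZ'\dashrightarrow\cX_\tau$ extracts no divisor. Therefore $\vol(\cN_\tau)=\cL_\tau^{n+1}$ and $\Kl_{\cZ'}\cdot\pos{\cN_\tau}=\Kl_{\cX_\tau}\cdot\cL_\tau^n$. Also $\Theta\cdot\pos{\cN_\tau}\geq\Theta\cdot\cN^n$, because $\Theta$ is nef. The hypothesis, applied to $\cL_\tau/(1+c\tau)$, gives
\[
\frac{d}{d\tau}\vol(\cN_\tau)\geq(n+1)\,\Theta\cdot\cN^n-\frac{\mu\vol(\cN_\tau)}{1+c\tau}.
\]
Pushing sections forward to $\cZ$ shows that
\[
\cN^{n+1}\leq\vol(\cN_\tau)\leq\vol\bigl(\cL+\tau(\Kl_\cZ+\Theta)\bigr).
\]
Integrate over $[0,\epsilon]$ and let $m\to\infty$. We obtain
\[
\vol\bigl(\cL+\epsilon(\Kl_\cZ+\Theta)\bigr)-\vol(\cL)\geq\epsilon\bigl((n+1)\Theta\cdot\pos{\cL}-\mu\vol(\cL)\bigr)-o(\epsilon).
\]
Now divide by $\epsilon$ and let $\epsilon\to0$. If $\cZ$ is a test configuration, we take $\cZ'$ equivariant, and then each $\cX_\tau$ is a test configuration.
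\end{proof}

\subsection{The Limit of a Model of Weight Zero}
In this subsection we assume that $M\geq0$ on all ample models, and that $(\cX,\cL)$ is an ample model with $M(\cX,\cL)=0$.

\begin{proposition}\label{p:survive}
If $K_X$ is pseudoeffective, then the proper transform of $X\times\{0\}$ is a component of $\cX_0$.
\end{proposition}

\begin{proof}
Let $\cZ$ be an snc model over $\cX$. Write $\cZ_0=\sum b_iE_i$, where $E_0$ is the proper transform of $X\times\{0\}$. Put $\cL_\tau=\cL-\tau E_0$. Choose a rational $T>0$ such that
\[
\cL_T=L+\sum d_ib_iE_i\qquad\text{with } d_0<d_i\text{ for all } i\neq0.
\]
After adding fibers to $\cL$, all $\cL_\tau$ with $0\leq\tau\leq T$ are positive. The masses $m_i(\tau)=b_iE_i\cdot\pos{\cL_\tau}$ are continuous and nonnegative, and their sum is $L^n$. The sections of multiples of $\cL_T$ depend only on $d_0$, so $m_0(T)=L^n$.

For a prime divisor $D\neq E_0$, comparison of restricted volumes gives $D\cdot\pos{\cL_\tau}\leq D\cdot\cL^n$. Hence $m_i(\tau)\leq m_i(0)$ for $i\neq0$. Moreover $K_X$ is a limit of effective $\Q$-divisors on $X$, and their pullbacks do not contain $E_0$. So $K_X\cdot\pos{\cL_\tau}\leq K_X\cdot\cL^n$.

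The pair $(X\times\PP^1,X\times\{0\})$ is plt. Thus $\Kl_\cZ=K_X+\sum_{i\neq0}A_ib_iE_i$, with all $A_i\geq a$ for some $a>0$. It follows that
\[
\Kl_\cZ\cdot\pos{\cL_\tau}\leq\Kl_\cZ\cdot\cL^n-a\bigl(m_0(\tau)-m_0(0)\bigr).
\]
We also have $\vol(\cL_\tau)=\cL^{n+1}-(n+1)\int_0^\tau m_0$. Proposition \ref{p:big} and $M(\cX,\cL)=0$ now give
\[
a\bigl(m_0(\tau)-m_0(0)\bigr)\leq|\mu|\int_0^\tau m_0 .
\]
If $m_0(0)=0$, Gr\"onwall's inequality gives $m_0(T)=0$, which is false. Hence $E_0\cdot\cL^n>0$, and $E_0$ is not contracted on $\cX$.
\end{proof}

The next lemma is the codimension one case of an argument of Odaka \cite{O}.

\begin{lemma}\label{l:nodal}
If $\cX_0$ is reduced, then $\cX$ is Gorenstein in codimension two and $\cX_0$ has only ordinary nodes in codimension one.
\end{lemma}

\begin{proof}
Let $Z\subset\cX_0$ be irreducible of dimension $n-1$. Take an ideal with zero set $Z$, and an snc model $\cZ$ over $\cX$ on which it becomes $\cO(-F)$. For small $\tau>0$ the class $\cL-\tau F$ is relatively semiample. We have $F\cdot\cL^n=0$, so differentiating $M(\cZ,\cL-\tau F)\geq0$ at $\tau=0$ gives
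\begin{equation}\label{e:first}
F\cdot\Kl_\cZ\cdot\cL^{n-1}\leq0.
\end{equation}
Up to a positive factor, this intersection number is computed on the normal surface obtained by localizing $\cX$ at the generic point of $Z$.

On a log resolution of that surface write $\Kl\equiv\sum A_iE_i$, with $E_i$ exceptional. Suppose that $A_1<0$. The intersection matrix is negative definite. So there is an effective exceptional $F$ such that $-F$ is relatively very ample and $-F\cdot E_1$ is much larger than the other $-F\cdot E_i$. Then $F\cdot\Kl>0$. This $F$ comes from a $Z$-primary ideal, contrary to \eqref{e:first}.

Hence all $A_i\geq0$. Since $\cX_0$ is Cartier, all discrepancies of the surface are nonnegative, so it is smooth or Du Val. The pair $(\cX,\cX_0)$ is then log canonical at the generic point of $Z$. By adjunction $\cX_0$ is smooth or nodal there.
\end{proof}

\subsection{Filtrations and Pluricanonical Forms}\label{s:filt}
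We describe a decreasing filtration of a finite dimensional space $V$ by its order function $\chi$, with $\chi(0)=\infty$. The total weight $\wt V$ is the sum of the values of $\chi$ on an adapted basis. Subspaces and quotients inherit filtrations, and $\wt$ is additive in exact sequences. We often use the following elementary fact. Suppose that an injection $V\to V'$ lowers orders by at most $a\geq 0$, and that the orders on $V'$ are bounded in absolute value by $b$. Then
\begin{equation}\label{e:inj}
\wt V\leq\wt V'+a\dim V+b(\dim V'-\dim V).
\end{equation}

Let $(Y,L)$ be a normal polarized variety of dimension $n$, and put $R_k=H^0(Y,kL)$. A filtration of $R=\bigoplus R_k$ is always assumed to satisfy $\chi(fg)\geq\chi(f)+\chi(g)$, and $|\chi|\leq Ck$ on $R_k\setminus0$. For a subvariety $Z$ of dimension $r$, give the image $R_k|_Z$ the quotient filtration and put
\[
e_Z(\chi)=\lim_{k\to\infty}r!\,k^{-r-1}\wt(R_k|_Z).
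\]
We extend $e_Z$ additively to cycles. By \cite{BC} the limit exists. It is also the limit, as $m\to\infty$, of the same quantity for the filtration generated in degree $m$. We call this \emph{Fujita approximation}.

Let $\tY\to Y$ be a resolution which is an isomorphism over the smooth locus. Let $(\cY,\cH)$ be a smooth model of $(\tY,L)$, with $\cH$ a relatively semiample line bundle. Fix $\epsilon_0>0$ such that $L+\epsilon K_{\tY}$ is big for $0\leq\epsilon\leq\epsilon_0$. For $0\leq l\leq\epsilon_0k$ put
\begin{gather*}
R_{k,l}=H^0(\tY,kL+lK_{\tY}),\\
\Lambda_{k,l}=H^0(\cY|_{\A^1},k\cH+lK_{\cY/\PP^1})\subset R_{k,l}[t^{\pm1}].
\end{gather*}
The \emph{filtration of the model} is
\begin{equation}\label{e:chi}
\chi(f)=\max\{\lambda:\ f=F(0)\text{ for some }F\in R_{k,l}[t]\cap t^\lambda\Lambda_{k,l}\}.
\end{equation}
It is multiplicative. Comparing $\cY$ with $\tY\times\PP^1$ on a common model shows that $|\chi|\leq Ck$. Multiplication by a fixed section of $aL\pm K_{\tY}$ lowers $\chi$ by a bounded amount.

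By the theory of elementary divisors, $R_{k,l}[t]$ has a basis $F_i$ such that the $t^{-\lambda_i}F_i$ form a basis of $\Lambda_{k,l}$. The $F_i(0)$ are then an adapted basis, with orders $\lambda_i$. So $\wt R_{k,l}$ is the relative length of the two lattices.

By a valuation on $Y$ we mean the trivial valuation or a positive rational multiple of a divisorial one. Let $A_{\tY}$ denote the log discrepancy. For large and divisible $m$ put
\[
\varphi_m(u)=\frac1m\max_{0\neq f\in R_m}\bigl(\chi(f)-u(f)\bigr).
\]
Since $mL$ is free, $|\varphi_m|\leq C$.

We use the following case of the extension theorem of Ein and Popa \cite[Theorem A]{EP}. \emph{Let $S$ be a smooth irreducible divisor on a projective manifold $\cW$, and let $P$ be a nef and big $\Q$-divisor with $S\not\subset\mathbf B_+(P)$. Let $l\geq1$. If $l(K_\cW+S+P)$ is Cartier and pseudoeffective, then all its sections on $S$ extend to $\cW$.}

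\begin{lemma}\label{l:ext}
For each large and divisible $m$ there are finitely many valuations $u_j$ with the following property. If $m$ divides $k$, $1\leq l\leq\epsilon_0k$ and $0\neq f\in R_{k,l}$, then
\[
\chi(f)\geq\min_j\bigl(u_j(f)+k\varphi_m(u_j)+lA_{\tY}(u_j)\bigr)-1.
\]
\end{lemma}

\begin{proof}
Let $x,y$ be coordinates on $\A^2$ and put $t=xy$. Glue $\tY\times\{x\neq0\}$ to the pullback of $\cY$ over $\{y\neq0\}$. We obtain a smooth variety $\cW^\circ$, proper over $\A^2\setminus0$, with a line bundle which we also call $\cH$. The sections of $k\cH+lK_{\cW^\circ/\A^2}$ form the free $\C[x,y]$-module with basis $x^{-\lambda_i}F_i(xy)$. Therefore, if $x^{-\lambda}f$ is the restriction of such a section to $\{y=0\}$, then $\chi(f)\geq\lambda$.

For $(k,l)=(m,0)$ this basis defines a morphism $\cW^\circ\to\PP^r$. The group $\C^*$ acts on the whole construction, through $(x,y)\mapsto(ax,a^{-1}y)$. Choose a smooth equivariant projective compactification $\cW$ with a morphism to $\PP^r\times\PP^2$, such that the closure $S$ of $\cW^\circ\cap\{y=0\}$ is smooth.

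Over the $x$-axis, $S$ is a $\C^*$-equivariant degeneration of $\tY$. Let $E_j$ be the components of its fiber over $x=0$, with multiplicities $b_j$. By \cite[\S4]{BHJ1} there are valuations $u_j$ such that
\[
\ord_{E_j}\Bigl(\sum g_ix^i\Bigr)=b_j\min_i\bigl(u_j(g_i)+i\bigr).
\]
The coefficient of $E_j$ in $\cO_{\PP^r}(1)-mL$ is $b_jm\varphi_m(u_j)$. Its discrepancy over $\tY\times\A^1$ is $b_j(1+A_{\tY}(u_j))-1\geq b_jA_{\tY}(u_j)$. Let $\lambda$ be the integer part of the minimum in the statement. Then $x^{-\lambda}f$ is a regular section of $lK_S+\cO_{\PP^r}(k/m)$ over the affine $x$-axis.

Put $P=\frac{k}{ml}\cO_{\PP^r}(1)+\cO_{\PP^2}(p)$ with $p$ large. Our section becomes a section of $l(K_S+P)$ on all of $S$. The morphism to $\PP^r\times\PP^2$ is an embedding near a general point of $S$. Hence $P$ is nef and big, and $S\not\subset\mathbf B_+(P)$. The class $K_\cW+S+P$ is big on the general fiber over $\PP^2$, so it is big for large $p$. The section therefore extends to $\cW$. On $\cW^\circ$ the form $dx\wedge dy/y$ identifies $K_\cW+S$ with $K_{\cW^\circ/\A^2}$. Thus $\chi(f)\geq\lambda$.
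\end{proof}

\subsection{An Inequality on the Components of the Limit}
Let $(\cX,\cL)$ be an ample model with reduced central fiber and $M(\cX,\cL)=0$. Replacing $L$ by a multiple, we take $\cL$ to be a line bundle. We assume one of the following.
\begin{enumerate}
\item[(a)] $(X,L)$ is K-semistable and $\cX$ is trivial.
\item[(b)] $M\geq0$ on all ample models.
\end{enumerate}
Let $Y$ be the normalization of a component of $\cX_0$, and write $L$ for $\cL|_Y$. Let $\Delta\subset Y$ be the conductor divisor of $\cX_0$. It is zero in case (a), and reduced in case (b) by Lemma \ref{l:nodal}. Take any $(\cY,\cH)$ as in section \ref{s:filt}, with its filtration $\chi$. For rational $\epsilon\in[0,\epsilon_0]$ put
\[
e(\epsilon)=\limsup_{k\to\infty}n!\,k^{-n-1}\wt R_{k,\epsilon k}.
\]
We identify prime divisors on $Y$ with their proper transforms on $\tY$.

\begin{proposition}\label{p:key}
Let $\delta\geq0$. Suppose that
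\[
\sum_{D\subset\Delta}\wt(R_{k,l}|_D)\leq-\delta\,\frac{k^n}{n!}
\]
for all large $k$ and all $0\leq l\leq\epsilon_0k$. Then, as $\epsilon\to0$,
\[
e(\epsilon)-e(0)+\epsilon\mu\,e(0)\geq\epsilon\delta-O(\epsilon^2).
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Choices.} Add fibers to $\cL$ so that it is ample and $\cL\geq L+2\cX_0$. For a large integer $c$, let $B$ be a general member of the Weil divisor class $c\cL-K_{\cX/\PP^1}$. This class is Cartier and free outside a set of codimension three. By Bertini's theorem the cycle $B\cap\cX_0$ is reduced, and its generic points are smooth points of $\cX_0$. Let $B_Y$ be its part on $Y$. Then $\Delta+B_Y$ is reduced and
\[
K_Y+\Delta+B_Y\sim cL.
\]

Let $A$ be the log discrepancy of the pair $(Y,\Delta+B_Y)$. It may take negative values. Write the pullback of $K_Y+\Delta+B_Y$ as $K_{\tY}+\Gamma$. This identifies $R_{k,l}$ with a subspace of $R_{k+cl}$, and $A(u)=A_{\tY}(u)-u(\Gamma)$. From now on $u(f)$ denotes the valuation of $f$ as an element of $R$.

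Since $\Delta+B_Y$ is reduced, a log resolution provides a homogeneous ideal $\fj\subset R$, with zero set of codimension at least two, such that
\begin{equation}\label{e:j}
A(u)\geq-u(\fj)\quad\text{for all }u.
\end{equation}
We also require $\ord_E\fj\geq\ord_E\Gamma$ for every exceptional divisor $E$ of $\tY\to Y$. Then any element of $\fj^l\cap R_{k+cl}$ which vanishes on $l(\Delta+B_Y)$ lies in $R_{k,l}$.

Choose $g\in\fj$ which vanishes on no component of $\Delta+B_Y$. For each component $D$, choose $g_D\in\fj$ which vanishes simply on $D$ and on no other component. We take all of these of the same degree.

Fix a small rational $\epsilon>0$ and a number $\eta>0$. By Fujita approximation, choose $m$ such that the filtration generated by $\chi$ in degree $m$ computes $e_Y(\chi)=e(0)$ and $e_B:=e_{B_Y}(\chi)$ to within $\eta$. Let $u_j$ be the valuations of Lemma \ref{l:ext}, together with the trivial one. Put
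\[
\varphi_j=\varphi_m(u_j),\qquad a_j=\max\bigl(A(u_j),-1/\epsilon\bigr).
\]
In the present notation the lemma reads
\begin{equation}\label{e:ext}
\chi(f)\geq\min_j\bigl(u_j(f)+k\varphi_j+lA(u_j)\bigr)-1,\qquad f\in R_{k,l}.
\end{equation}
For divisible $k$ and $l=\epsilon k$, define a filtration on $R_{k+cl}$ by
\[
\psi(f)=\min_j\bigl(u_j(f)+k\varphi_j+la_j\bigr).
\]
It satisfies $-(C+1)k\leq\psi\leq Ck$. Put
\[
U=\lim_{k\to\infty}n!\,k^{-n-1}\wt(R_{k+cl},\psi).
\]
We bound $U$ from above on $Y$, and from below on $\cX$. Constants implied by $O(\cdot)$ do not depend on $\epsilon,\eta,m,k$, or on the parameter $s$ below.

\smallskip
\emph{Step 2. The upper bound.} We claim that
\begin{equation}\label{e:upper}
U\leq e(\epsilon)+\epsilon(ne_B-\delta)+O(\epsilon^2).
\end{equation}
Take $C$ to be an integer. Let $V\subset R_{k+cl}$ consist of the sections vanishing on $l(\Delta+B_Y)$, and put $V'=V\cap\fj^{(2C+1)l}$. Then $V'\subset R_{k,l}\subset V$.

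The codimension of $V'$ in $V$ is $O(\epsilon^2k^n)$. For $n=1$ we may take $\fj=R$. For $n\geq2$, choose $h_1,h_2\in\fj$ with common zeros of codimension two. Then $R/(h_1^p,h_2^p)$ is filtered by $p^2$ quotients of shifts of $R/(h_1,h_2)$, which gives the estimate.

Let $0\neq f\in V'$. If $a_j\neq A(u_j)$, then $u_j(\fj)\geq1/\epsilon$ by \eqref{e:j}, and so
\[
u_j(f)+k\varphi_j+lA(u_j)\geq2Cl\,u_j(\fj)-Ck\geq Ck\geq\psi(f).
\]
By \eqref{e:ext}, $\chi\geq\psi-1$ on $V'$. Hence \eqref{e:inj} gives, for large $k$,
\begin{equation}\label{e:V}
\wt(V,\psi)\leq\wt(R_{k,l},\chi)+O(\epsilon^2k^{n+1}).
\end{equation}

Now pass from $R_{k+cl}$ to $V$ by imposing vanishing along the components of $\Delta+B_Y$, one order at a time. Each component $D$ gives $l$ successive quotients. Let $Q$ be the quotient which records the term of order $i$ along $D$, where $0\leq i<l$. Multiplying arbitrary sections by powers of the $g_{D'}$ shows that
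\[
\dim Q\geq\bigl(L^{n-1}\cdot D-O(\epsilon)\bigr)\frac{k^{n-1}}{(n-1)!}.
\]
Put
\[
h=g^{l+i}\,g_D^{\,l-i}\prod_{D'\neq D}g_{D'}^{\,l},\qquad k'=k+\deg h=k+O(l).
\]
The number $k'$ does not depend on $i$ or $D$. Multiplication by $h$ induces an injection $Q\to R_{k',l}|_D$, whose cokernel has dimension $O(\epsilon k^{n-1})$. By \eqref{e:j} we have $u_j(h)+lA(u_j)\geq la_j$. So by \eqref{e:ext} the injection lowers orders by $O(l)$. It follows that
\[
\wt Q\leq\wt(R_{k',l}|_D)+O(\epsilon k^n).
\]

For $D\subset\Delta$ we apply the hypothesis to the sum of these bounds. For $D\subset B_Y$, we multiply further by the $l$th power of a fixed section of some $aL-K_{\tY}$ which does not vanish on $D$. This injects $Q$ into $R_{k'+al}|_D$ with the same estimates. Hence
\[
\wt Q\leq e_D(\chi)\frac{k^n}{(n-1)!}+O(\epsilon k^n).
\]
Adding the weights of all the quotients to \eqref{e:V} proves \eqref{e:upper}.

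\smallskip
\emph{Step 3. Lifting the valuations.} For every small rational $s>0$ there are distinct divisorial valuations $v_j$ on $\cX$, with $v_j(t)=1$, such that
\begin{gather}
A_{(\cX,\cX_0+B)}(v_j)=sA(u_j),\label{e:v1}\\
\min\bigl(su_j(f|_Y),\tfrac12\bigr)\leq v_j(f)\leq su_j(f|_Y)\label{e:v2}
\end{gather}
for all regular local sections $f$ of powers of $\cL$.

For the trivial valuation take $v_j=\ord_Y$. Suppose that $u_j=r\ord_F$. Choose a log resolution of $(\cX,\cX_0+B)$ on which $F$ is a component of $Y'\cap E$. Here $Y'$ is the proper transform of $Y$, and $E$ is another component of the central fiber, of multiplicity $b$. This can be arranged by blowing up $F$. Let $v_j$ be the monomial valuation at the generic point of $F$, with weights $1-srb$ on $Y'$ and $sr$ on $E$. Then \eqref{e:v2} holds for small $s$. The log discrepancy of $Y'$ is $0$, and that of $E$ is $A(\ord_F)$ by adjunction. This gives \eqref{e:v1}.

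In case (a) we take instead $v_j(\sum f_it^i)=\min_i(su_j(f_i)+i)$. These valuations are $\C^*$-invariant, and they have the same two properties for small $s$.

Let $\cZ$ be an snc model over $\cX$ on which $v_j=\ord_{E_j}/b_j$ for divisors $E_j$. In case (a) take it equivariant. Let $\Xi$ be the part of the divisor $\cZ_0$ supported on the exceptional divisors over $\cX$ other than the $E_j$. For $0\leq\tau\leq\epsilon$ put
\[
\cL_\tau=(1+c\tau)\cL+s\sum_j(\varphi_j+\tau a_j)b_jE_j+\Xi.
\]
For small $s$, the class $\cL_\tau/(1+c\tau)$ is positive. A section of $k\cL_\tau$ has poles of order at most $sCk$ along $\cX_0$. So increasing the coefficients of $\Xi$ adds no sections, and
\begin{equation}\label{e:xi}
E\cdot\pos{\cL_\tau}=0\quad\text{for every component $E$ of }\Xi.
\end{equation}
Define
\[
\Phi(\tau)=\frac{\vol(\cL_\tau)-(1+c\tau)^{n+1}\cL^{n+1}}{(n+1)s},
\]
and let $B'$ denote the proper transform of $B$ on any model over $\cX$.

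\smallskip
\emph{Step 4. Volume estimates.} We claim that for $s$ small enough
\begin{gather}
\Phi(\epsilon)\leq U,\qquad\Phi(0)\geq e(0)-O(\eta),\label{e:vol}\\
B'\cdot\pos{\cL_\tau}\geq(1+c\tau)^nB\cdot\cL^n+s\bigl(ne_B-O(\epsilon+\eta)\bigr).\label{e:res}
\end{gather}

For the first inequality, let $\Lambda$ and $H$ be the lattices of sections of $k\cL_\epsilon$ and $(k+cl)\cL$ over $\A^1$. By positivity, their relative length is the difference of the dimensions of the spaces of global sections. It equals
\[
\sum_{i<0}\dim G_i-\sum_{i\geq0}\operatorname{codim}G_i,\qquad G_i=\operatorname{im}\bigl(H\cap t^{-i}\Lambda\to H/tH\bigr).
\]
By \eqref{e:v2}, restriction to $Y$ maps $G_i$ into $\{\psi\geq-i/s\}$. For $i<0$ this map is injective, because elements of $G_i$ vanish on the other components of $\cX_0$. The cokernel of $H/tH\to R_{k+cl}$ has dimension $O(k^{n-1})$, and only $O(k)$ indices contribute. Hence the relative length is at most $s\wt(R_{k+cl},\psi)+O(k^n)$. Thus $\Phi(\epsilon)\leq U$.

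For the lower bounds, let $\beta=(\beta_j)$ be either $(\varphi_j)$ or $(\varphi_j+\epsilon\min(a_j,0))$. Filter $R$ by
\[
\psi^\beta(f)=\min_j\bigl(u_j(f)+k\beta_j\bigr),\qquad f\in R_k.
\]
For the first choice, $\psi^\beta\geq\chi$ on $R_m$. So $e_Y(\psi^\beta)\geq e(0)-\eta$ and $e_{B_Y}(\psi^\beta)\geq e_B-\eta$. By \eqref{e:j}, multiplication by $g^{\lceil2\epsilon k\rceil}$ maps the first filtration to the second with a loss of $O(\epsilon k)$. So for the second choice, $e_{B_Y}(\psi^\beta)\geq e_B-\eta-O(\epsilon)$.

Filter the section ring of $\cX_0$ as follows. Put $\widehat\psi(f)=\psi^\beta(f|_Y)$ if $f$ vanishes on all the other components, and $\widehat\psi(f)=\min(\psi^\beta(f|_Y),0)$ otherwise. This is multiplicative and linearly bounded. Let $Z$ be a component of $\cX_0$ or of $B\cap\cX_0$. There is an element of the conductor ideal which is nonzero on $Z$ and vanishes on the components of $\cX_0$ not containing $Z$. Multiplying by it shows that $e_Z(\widehat\psi)\geq e_Z(\psi^\beta)$ if $Z$ comes from $Y$, and that $e_Z(\widehat\psi)\geq0$ otherwise. Choose a large $p$ such that the filtration generated in degree $p$ computes all these numbers to within $\eta$.

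Take a $\widehat\psi$-adapted basis $f_i$ of $H^0(\cX_0,p\cL)$, and lift it to sections $\widetilde f_i$ near $t=0$. Let $p\cN$ be the class, on a blow-up of $\cX$, generated near the central fiber by the $t^{-s\widehat\psi(f_i)}\widetilde f_i$. Fractional exponents are interpreted by raising all generators to a common power. For small $s$, the class $\cN$ is positive and nef, it lies between $\cL\pm O(s)\cX_0$, and by \eqref{e:v2}
\[
\cN\leq\cL+s\sum_j\beta_jb_jE_j+\Xi.
\]

Consider the Chow form of $\cX$ in the coordinates $\widetilde f_i$. It is a power series in $t$, whose constant term is the Chow form of $\cX_0$. The number $p^{n+1}(\cN^{n+1}-\cL^{n+1})$ is the order of its pole after the coordinates are rescaled as above. For small $s$ this order is determined by the constant term. It is therefore $s$ times the Chow weight of $\cX_0$. By \cite[\S2]{Mu}, that weight is $(n+1)p^{n+1}$ times $e_{\cX_0}$ of the filtration generated in degree $p$. The same argument applies to $B$. We obtain
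\begin{align*}
\cN^{n+1}&\geq\cL^{n+1}+(n+1)s\bigl(e_Y(\psi^\beta)-O(\eta)\bigr),\\
B'\cdot\cN^n&\geq B\cdot\cL^n+ns\bigl(e_{B_Y}(\psi^\beta)-O(\eta)\bigr).
\end{align*}

The first choice of $\beta$ gives the lower bound for $\Phi(0)$. For the second choice, $\cL_\tau\geq c\tau\cL+\cN$ for all $\tau\in[0,\epsilon]$. Comparison of restricted volumes gives
\begin{align*}
B'\cdot\pos{\cL_\tau}&\geq B'\cdot(c\tau\cL+\cN)^n\\
&=(1+c\tau)^nB\cdot\cL^n+(B'\cdot\cN^n-B\cdot\cL^n)+O(s\epsilon).
\end{align*}
This proves \eqref{e:res}.

\smallskip
\emph{Step 5. Conclusion.} By \eqref{e:v1},
\[
\Kl_\cZ+B'\sim_\Q c\cL+s\sum_jA(u_j)b_jE_j
\]
modulo components of $\Xi$. Since $a_j\geq A(u_j)$, equation \eqref{e:xi} and Proposition \ref{p:big} give
\begin{align*}
\frac1{n+1}\frac d{d\tau}\vol(\cL_\tau)&\geq(\Kl_\cZ+B')\cdot\pos{\cL_\tau}\\
&\geq B'\cdot\pos{\cL_\tau}-\frac{\mu\vol(\cL_\tau)}{(n+1)(1+c\tau)}.
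\end{align*}
On the other hand, $M(\cX,\cL)=0$ says that
\[
c\,\cL^{n+1}=B\cdot\cL^n-\frac{\mu}{n+1}\cL^{n+1}.
\]
Subtract $(1+c\tau)^n$ times this identity and use \eqref{e:res}. The result is
\[
\Phi'(\tau)+\frac{\mu}{1+c\tau}\Phi(\tau)\geq ne_B-O(\epsilon+\eta).
\]
Multiply by $(1+c\tau)^{\mu/c}$, integrate, and apply \eqref{e:vol}. We find
\[
U\geq e(0)+\epsilon\bigl(ne_B-\mu\,e(0)\bigr)-O(\epsilon^2+\eta).
\]
Compare this with \eqref{e:upper}, and let $\eta\to0$.
\end{proof}

\subsection{Actions of the Additive Group}
Let $\xi$ be a nilpotent endomorphism of a finite dimensional space $V$. The lattice $\exp(\xi/t)V[t]$ defines a filtration $\chi$ of $V$ by \eqref{e:chi}. It is the monodromy filtration of $\xi$, but we need only three properties.
\begin{enumerate}
\item $\wt V=0$, because $\det\exp(\xi/t)=1$.
\item A linear map commuting with $\xi$ does not lower $\chi$.
\item If $V$ is a Jordan block of size $h+1$ and $f\notin\xi V$, then $\chi(f)\leq-h$. Indeed, $\exp(-\xi/t)F$ has a pole of order $h$ whenever $F(0)=f$.
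\end{enumerate}

Suppose that $\Ga$ acts nontrivially on a normal polarized variety $(Y,L)$, with generator $\xi$. Take $\tY$ equivariant. Let $(\cY,\cH)$ be $(\tY,L)\times\PP^1$, reglued near $t=0$ by $\exp(\xi/t)$. The filtration of this model on $R_{k,l}$ is the one just described. By (1),
\begin{equation}\label{e:zero}
e(\epsilon)=0\quad\text{for all }\epsilon.
\end{equation}

\begin{lemma}\label{l:Ga}
Let $D\subset Y$ be an invariant prime divisor.

\noindent i) $\wt(R_{k,l}|_D)\leq0$.

\noindent ii) If $D$ is fixed pointwise, there are $\delta,\epsilon_0>0$ such that $\wt(R_{k,l}|_D)\leq-\delta k^n/n!$ for all large $k$ and all $0\leq l\leq\epsilon_0k$.
\end{lemma}

\begin{proof}
Put $Q=R_{k,l}|_D$. By (2), the quotient filtration on $Q$ is at most the filtration defined by the action of $\xi$ on $Q$. So i) follows from (1).

In ii), $\xi$ acts on $Q$ as zero. Hence all orders on $Q$ are at most $0$. Suppose that an element of $Q$ has a lift of order at least $-j$. Decompose the lift into Jordan blocks, and discard the terms in the image of $\xi$, which restrict to zero. By (2) and (3), we are left with a lift $f$ such that $\xi^{j+1}f=0$. On every nontrivial orbit, $f$ is then a polynomial of degree at most $j$.

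It suffices to find $\kappa>0$ and a subspace $Q'\subset Q$, of dimension at least a fixed positive multiple of $k^{n-1}$, whose nonzero elements force $j\geq\kappa k$. Near a general point of $D=\{x_1=0\}$ write $\xi=x_1^r\xi'$, where $r\geq1$ and $\xi'$ does not vanish.

Suppose first that $\xi'$ is transverse to $D$. Then a general point of $D$ is the point at infinity of a general orbit. If $f|_D\neq0$, the degree of $f$ as a polynomial on that orbit equals the degree of $kL+lK_{\tY}$ on its closure. This is at least $k/2$ when $\epsilon_0$ is small. We take $Q'=Q$.

Suppose next that $\xi'$ is tangent to $D$. Choose a section $h$ of a multiple of $L$ whose zero set $H$ in $D$ is smooth and transverse to $\xi'$ near our point. Let $Q'$ consist of the elements vanishing to order at least $\kappa k$ along $H$. If $0\neq f|_D\in Q'$, then $f$ has an isolated zero of order at least $\kappa k$ on some local integral curve of $\xi'$ in $D$. By Hurwitz's theorem it has at least $\kappa k$ isolated zeros, counted with multiplicity, on each nearby integral curve. Those which lie outside $D$ are discs in orbits. Hence $j\geq\kappa k$.

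Finally, fix a section $\omega$ of some $aL+K_{\tY}$ which does not vanish on $D$. In the first case $Q'$ contains the multiples of $\omega^l$ by elements of $R$. In the second it contains the multiples of $\omega^lh^{\lceil\kappa k\rceil}$. For small $\kappa$ and $\epsilon_0$, this gives the required bound on $\dim Q'$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{t:models}]
i) After base change we may assume that $\cX_0$ is reduced. We may also assume that $\cL$ is a positive line bundle. Let $\cY$ be an snc model over $\cX$, and let $\cH$ be the pullback of $\cL$. Apply case (a) of Proposition \ref{p:key} to the trivial model, with $Y=\tY=X$, $\delta=0$, and this $(\cY,\cH)$. By positivity,
\[
e(\epsilon)=\frac{1}{n+1}\vol(\cH+\epsilon K_{\cY/\PP^1}).
\]
Dividing the inequality of the proposition by $\epsilon$ and letting $\epsilon\to0$ gives
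\[
K_{\cY/\PP^1}\cdot\cH^n+\frac{\mu}{n+1}\cH^{n+1}\geq0.
\]
By the projection formula the left hand side is $M(\cX,\cL)$.

\smallskip
ii) Consider the finitely generated $\C[t]$-algebra
\[
\cR=\bigoplus_kH^0(\cX|_{\A^1},k\cL)\subset\bigoplus_kH^0(X,kL)[t^{\pm1}].
\]
The model is a test configuration if and only if $\cR$ is stable under $\theta=t\partial_t$. This property descends under normalized base change, because $\cR$ is the ring of Galois invariants of the new algebra. So we may assume that $\cX_0$ is reduced.

Let $r\geq1$ be minimal such that $t^r\theta$ preserves $\cR$. Then $t^r\theta$ induces a nonzero derivation $\xi$ of degree zero on $\cR/t\cR$. For fixed $k$, the lattice $\cR_k$ lies between $t^aH^0(X,kL)[t]$ and $t^{-a}H^0(X,kL)[t]$ for some $a$. Hence $(t^r\theta)^i\cR_k\subset t\cR_k$ for large $i$. Thus $\xi$ is locally nilpotent, and it generates a $\Ga$-action on $(\cX_0,\cL)$. Since $\cX_0$ is reduced and $\Ga$ has no characters, the action is nontrivial on some component.

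Suppose that it is trivial on another. The fiber $\cX_0$ is connected in codimension one, as one sees by cutting $\cX$ down to a normal surface with general hyperplanes. So there are two components which meet in a divisor, and on exactly one of which the action is nontrivial. Let $Y$ be the normalization of that one. All components of $\Delta$ are invariant, and at least one is fixed pointwise.

By Lemma \ref{l:Ga}, the hypothesis of Proposition \ref{p:key} holds with some $\delta>0$. Case (b) of that proposition applies, by part i). In view of \eqref{e:zero}, it gives $0\geq\epsilon\delta-O(\epsilon^2)$. This is a contradiction.

\smallskip
iii) Since $X$ is not uniruled, $K_X$ is pseudoeffective \cite{BDPP}. By Proposition \ref{p:survive}, the proper transform of $X\times\{0\}$ is a component of the central fiber, both before and after base change. Its local ring is stable under $\theta$. So $t^r\theta$ acts as zero on its function field for every $r\geq1$. The action constructed in ii) would therefore be trivial on this component, which is impossible. Hence the model is a test configuration.
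\end{proof}

\begin{proof}[Proof of Theorem \ref{t:arcs}]
By Theorem \ref{t:models} i), all three terms in \eqref{e:w} are nonnegative. This proves i).

If $w(\gamma)=0$, all three vanish. When $X$ is not uniruled, the model $(\cX,\cL)$ of $\gamma$ is then a test configuration. The lattice $H^0(\cX|_{\A^1},\cL)$ is thus $\C^*$-invariant, so it is the lattice of a one parameter subgroup $\lambda$ of $GL(N+1,\C)$. It contains the lattice of $\gamma$. Hence there are finite birational morphisms $\cX\to\cX_\lambda\to\cX_\gamma$. So $\lambda$ has the same model as $\gamma$, and $q(\lambda)\leq q(\gamma)=0$. By \eqref{e:w}, the generalized Futaki invariant of $\lambda$ is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
We use the following facts from \cite{P,BHJ2,DR}.
\begin{itemize}
\item Up to bounded functions, $\nu$ and $J$ are linear combinations of finitely many functions $\log\|\sigma v\|$ on $G$. Here each $v$ is a nonzero vector in a representation of $G$.
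\item Along a convergent arc, $\nu=c_0M\log|t|^{-2}+O(1)$. Here $c_0>0$ is a constant and $M$ is the invariant of the model of the arc.
\item $J$ is bounded along an arc with trivial model. It tends to infinity along a one parameter subgroup with nontrivial model.
\end{itemize}

i) The condition on one parameter subgroups is clearly necessary. Assume that it holds. Choose a smooth projective compactification of $G$, with simple normal crossing boundary $\sum D_i$, on which all the maps $\sigma\mapsto[\sigma v]$ are morphisms. If $x_i$ is a local equation of $D_i$, then near any boundary point
\[
\nu=\sum a_i\log|x_i|^{-2}+O(1),\qquad J=\sum b_i\log|x_i|^{-2}+O(1).
\]
The constants $a_i$ and $b_i$ are the slopes along an arc transverse to $D_i$ at a general point. By Theorem \ref{t:models} i), $a_i\geq0$.

Suppose that $a_i=0$. By Theorem \ref{t:models} iii), the model of this arc is a test configuration. As in the previous proof, it is the model of a one parameter subgroup. After base change and multiplication by scalars, we may take this subgroup in $G$. The K-energy is bounded along it, so by assumption the model is trivial. Hence $b_i=0$.

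There is therefore an $\epsilon>0$ with $a_i\geq\epsilon b_i$ for all $i$. By compactness $\nu\geq\epsilon J-C$ on $G$, and so $X$ is CM stable.

\smallskip
ii) If $(X,L)$ is K-stable, then $M>0$ on every nontrivial ample test configuration. So the condition in i) holds for every very ample power of $L$. Conversely, up to base change and the addition of fibers, every ample test configuration is the model of a one parameter subgroup for some power of $L$. If it is nontrivial, then $J\to\infty$ along this subgroup, and CM stability gives $M>0$.
\end{proof}

\end{document}
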